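\documentclass{llncs}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\dl}[1]{\ensuremath{\mathcal{#1}}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\subs}{\sqsubseteq}
\newcommand{\subst}{\sqsubseteq^{*}}
\newcommand{\cn}[1]{\mathsf{#1}}
\newcommand{\st}{\mathsf{st}}
\newcommand{\lk}{\mathsf{lk}}
\newcommand{\Vis}{\mathsf{Vis}}
\newcommand{\Ack}{\mathrm{Ack}}
\newcommand{\nx}{\mathit{next}}
\newcommand{\col}{\mathit{col}}
\newcommand{\conp}{\textnormal{\textsc{coNP}}}
\newcommand{\ack}{\textnormal{\textsc{Ackermann}}}

\title{Data complexity and undecidability of conjunctive query answering over \dl{SHOIQ} knowledge bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Ortiz, Calvanese, Eiter and Franconi~\cite{ocef} gave a \conp{} bound on the data complexity of conjunctive query entailment in \dl{SHIQ}. We determine what becomes of this bound when nominals are added. In \dl{SHOIQ} the problem is undecidable, even for a fixed terminology and a fixed query. This settles the decidability question for OWL~DL and OWL~2~DL. The \conp{} bound does hold in \dl{SHOIQ} if no transitive sub-role of a query role has a proper sub-role. It holds for arbitrary conjunctive queries as soon as any one of transitivity, role hierarchies, nominals, inverses and number restrictions is dropped. Finally, the combined complexity for \dl{ALCOIF}, \dl{ALCHOIQ} and \dl{SOIQ} is \ack-complete.
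\end{abstract}

\section{Introduction}

When a description logic (DL) ontology is used to query a large data set, the ontology and the query are comparatively small, and the natural cost measure is data complexity. For conjunctive queries this is \conp-hard in quite weak DLs~\cite{schaerf}. A matching upper bound for \dl{SHIQ} is the main result of~\cite{ocef}. The journal version~\cite{oce08} states the bound for queries with simple roles only, and covers \dl{SHOQ} and \dl{SHOI} as well. For \dl{SHIQ} with arbitrary roles in the query it is proved in~\cite{ghls}, and for the guarded two-variable fragment with counting in~\cite{ph}. Decidability is known for much richer queries as long as nominals, inverses and counting do not all occur~\cite{ceo}.

Much less is known when these three constructs occur together, as they do in OWL~DL. Rudolph and Glimm~\cite{rg} proved decidability for \dl{ALCHOIQ}$b$, and hence for \dl{SHOIQ} when the query has only simple roles. Their proof gives no bound on the combined or the data complexity, and it leaves arbitrary queries open. The best lower bound we know of is co-\textsc{N2ExpTime}-hardness for \dl{ALCOIF}, due to Glimm, Kazakov and Lutz~\cite{gkl}. Rudolph~\cite{rud} proved undecidability for two neighbouring problems: entailment over \emph{finite} models in \dl{SHOIF}, and entailment of two-way regular path queries in \dl{ALCOIF}.

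We answer these questions for the usual semantics, in which models may be infinite. Call a query \emph{tame} if no transitive sub-role of one of its roles has a proper sub-role. Queries with simple roles are tame, and so are all queries over \dl{ALCHOIQ} or \dl{SOIQ}. Entailment of tame queries in \dl{SHOIQ} is \conp-complete in data complexity and \ack-complete in combined complexity (Theorems~\ref{thm:main} and~\ref{thm:ack}). One transitive role with one proper sub-role makes entailment undecidable (Theorem~\ref{thm:undec}). The upper bound proof also covers arbitrary queries in \dl{SHIQ}, \dl{SHOQ} and \dl{SHOI}, so we obtain the data complexity for every combination of the five features of \dl{SHOIQ}.

The obstacle to forest-shaped models is that an element counted by a nominal cannot be copied freely, so that it acts as a new nominal. From~\cite{rg} we take the idea of exchanging such elements for harmless ones with a similar neighbourhood. There the substitutes are limits of infinite sequences. We find them in the given model, after promoting a number of elements to nominals, and we bound this number independently of the data. The lower bounds build on an idea from~\cite{gkl}: a functional role starting at a nominal, together with addresses compared by the query, can force elements to be unique. Our addresses are written with the elements whose uniqueness has already been forced.

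\section{Preliminaries}

\subsection{\dl{SHOIQ} Knowledge Bases}

\begin{definition}[Knowledge base]
A \emph{role} is a role name $r$ or its inverse $r^-$, with $(r^-)^-=r$. An \emph{R-Box} $\mathcal R$ is a finite set of role inclusions $R\subs S$ and of declarations that a role name, and with it its inverse, is \emph{transitive}. The \emph{sub-role} relation $\subst$ is the least preorder that contains the inclusions and is closed under inverting both sides. A sub-role of $S$ other than $S$ is \emph{proper}. A role is \emph{simple} if it has no transitive sub-role.

\emph{Concepts} are built from concept names, $\top$, $\bot$ and \emph{nominals} $\{o\}$ by $\neg$, $\sqcap$, $\sqcup$, $\exists R.C$, $\forall R.C$ and, for simple $S$, the \emph{number restrictions} ${\geq}m\,S.C$ and ${\leq}m\,S.C$. A \emph{T-Box} $\mathcal T$ is a finite set of concept inclusions $C\subs C'$. An \emph{A-Box} $\mathcal A$ is a finite set of assertions $A(a)$, $R(a,b)$ and $a\neq b$, where $A$ is a concept name. A \emph{knowledge base} is a triple $K=\langle\mathcal A,\mathcal R,\mathcal T\rangle$.
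\end{definition}

Interpretations $\I=(\Delta^\I,\cdot^\I)$ and models are defined as usual~\cite{rg}. We treat transitivity declarations as axioms, which an arbitrary interpretation may violate. The logic \dl{SHOIQ} extends \dl{ALC} by five \emph{features}: transitive roles (\dl{S}), role inclusions (\dl{H}), nominals (\dl{O}), inverses (\dl{I}) and number restrictions (\dl{Q}). The letter \dl{F} means that number restrictions occur only in functionality axioms $\top\subs{\leq}1\,S.\top$. Numbers may be written in binary.

\subsection{Conjunctive Queries over Knowledge Bases}

A \emph{conjunctive query} (CQ) is an existentially closed conjunction of atoms $A(x)$ and $R(x,y)$, whose terms are variables or individuals. A \emph{UCQ} is a finite disjunction of CQs. A \emph{match} is an assignment that satisfies some disjunct. A \emph{countermodel} is a model of $K$ in which the query $Q$ has no match, and $K\models Q$ means that there is no countermodel.

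\begin{definition}[Tame query]
Let $\TT$ be the set of transitive roles that have no proper sub-role. A UCQ $Q$ is \emph{tame} for $K$ if every transitive sub-role of a role in $Q$ belongs to $\TT$.
\end{definition}

The set $\TT$ is closed under inverses. We call $\langle\mathcal R,\mathcal T,Q\rangle$ the \emph{schema}. For \emph{data complexity} the schema is fixed and $\mathcal A$ is the input. For \emph{combined complexity} both are input. Assertions whose concept or role name does not occur in the schema do not affect entailment, so we assume there are none. We write $\cn{Ind}$ for the set of individuals in $K$ and $Q$, assumed non-empty, and $n$ for the largest number of atoms in a disjunct of $Q$.

\subsubsection{Normal Form.}
For the upper bounds we introduce names for subconcepts in the standard way, so that every T-Box axiom has one of the forms
\[
\begin{array}{ll@{\qquad}ll}
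\text{(N1)} & A_1\sqcap\dots\sqcap A_i\subs B_1\sqcup\dots\sqcup B_j & \text{(N4)} & A\subs{\geq}m\,R.B\\
\text{(N2)} & A\equiv\{o\} & \text{(N5)} & A\subs{\leq}m\,R.B\\
\text{(N3)} & A\subs\forall R.B
\end{array}
\]
with concept names $A,B,A_1,B_1,\dots$ and $i,j\geq0$. We read $\exists R.B$ as ${\geq}1\,R.B$. Thus $R$ is simple in (N5), and in (N4) unless $m=1$. Form (N5) is needed only if $K$ has number restrictions.

Next, for each of these axioms $A\subs\forall R.B$ and each transitive $T\subst R$, we add $A\subs\forall T.B_T$, $B_T\subs\forall T.B_T$ and $B_T\subs B$, with $B_T$ fresh. Every model extends to the new axioms by reading $B_T$ as $B\sqcap\forall T.B$. Both steps preserve entailment and tameness, and they introduce neither nominals nor inverses.

A \emph{premodel} is an interpretation that satisfies all of $K$ except possibly the transitivity declarations. If $\J$ satisfies the role inclusions, its \emph{closure} $\overline\J$ is obtained by adding to each $R^\J$ the transitive closure of $T^\J$, for all transitive $T\subst R$.

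\begin{lemma}\label{lem:closure}
$\overline\J$ satisfies $\mathcal R$, and every homomorphism from $\J$ to an interpretation satisfying $\mathcal R$ is also a homomorphism from $\overline\J$. If $\J$ is a premodel, then $\overline\J\models K$.
\end{lemma}
\begin{proof}
For transitive $R$, the relation $R^{\overline\J}$ is the transitive closure of $R^\J$. With this, the first sentence follows from the definition. Concept names and simple roles are unchanged, so (N1), (N2), (N5) are preserved, and adding edges cannot violate $\mathcal A$ or (N4). Finally, (N3) is preserved because $B_T$ propagates along $T$-paths. \qed
\end{proof}

\subsubsection{Fast-Growing Functions.}
Let $F_0(x)=x+1$, let $F_{j+1}(x)=F_j^{x+1}(x)$, where the exponent denotes iteration, and let $\Ack(x)=F_x(x)$. The value $F_j(x)$ is monotone in $j$ and $x$, and $F_2(x)\geq 2^x$. The class \ack{} consists of the problems decidable in time $\Ack(\pi(x))$ on inputs of size $x$, for some primitive recursive $\pi$. Applying a primitive recursive function to such a time bound does not enlarge the class~\cite{schmitz}. We call a parameter \emph{small} if it is a primitive recursive function of the schema alone.

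\section{An Entailment Algorithm}

The algorithm searches for countermodels that consist of a finite core with trees attached. The trees may have edges to a bounded set of core elements, called hubs. Guessing a core and summarising the trees is a familiar route to data complexity bounds; see in particular~\cite{bed}. The main work, done in Section~\ref{sec:answering}, is to bound the number of hubs.

\subsection{Forests}

The \emph{type} of an element records the concept names it belongs to and the roles for which it has a loop. An element $x$ \emph{counts} an element $y\neq x$ if $A(x)$, $R(x,y)$ and $B(y)$ hold for some axiom (N5). This depends only on the two types and on the simple roles between $x$ and $y$. Let $\theta$ be the number of types, $\nu$ the number of nominals, and $D$ the sum of the numbers $m$ over all axioms (N4) and (N5). Put $b=D+\theta|\TT|$. All these parameters are small.

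\begin{definition}[$p$-forest]
A \emph{$p$-forest} is a premodel $\J$ whose domain is arranged into disjoint trees of outdegree at most $b$. The roots form the \emph{core} $\Gamma$, and the other elements are called \emph{tree nodes}. A set $N\subseteq\Gamma$ of \emph{hubs} is given, and the following hold.
\begin{enumerate}[(P1)]
\item $|N|\leq p$, $|\Gamma|\leq|\cn{Ind}|+(D+1)p$, and all individuals denote core nodes.
\item Every role edge at a tree node is a loop, joins a parent and a child, or has a hub as its other end.
\item No hub counts a tree node.
\item Every core node has the witnesses required by (N4) among the core nodes and its own children.
\end{enumerate}
The forest \emph{refutes} $Q$ if $Q$ has no match in $\overline\J$.
\end{definition}

\begin{definition}[Piece and profile]
Suppose that $N\subseteq\Gamma$ and an interpretation on $\Gamma$ are given, and let $c\in\Gamma$. A \emph{piece at $c$} is an interpretation on the \emph{interface} $N\cup\{c\}$ and on new tree nodes, which form a tree of outdegree at most $b$ with root $c$. It must agree with the given interpretation on the interface, and satisfy (P2), (P3), (N3) and the role inclusions. Its tree nodes must satisfy (N1), (N4) and (N5), and belong to no concept $A$ of an axiom (N2).

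The \emph{profile} of a piece consists of:
\begin{enumerate}[(a)]
\item a list giving, for each child of $c$, its type and the roles from $c$ to it;
\item the set of all restrictions of the closure of the piece to the interface plus at most $2n$ tree nodes, up to renaming of tree nodes.
\end{enumerate}
\end{definition}

\subsection{The Forest Algorithm}

Given $K$, $Q$ and $p$, the algorithm runs as follows.
\begin{enumerate}
\item Guess $N\subseteq\Gamma$ and an interpretation on $\Gamma$. Check (P1), the A-Box, the role inclusions and (N1)--(N3).
\item For every $c\in\Gamma$ guess a profile, and check that some piece at $c$ has it.
\item Check (N4) and (N5) at every $c\in\Gamma$, with respect to the core nodes and the children listed in the profile of $c$.
\item Let $\J^*$ be the union of the core with one copy of each structure in part (b) of each profile, the copies having disjoint tree nodes. Accept iff $Q$ has no match in the closure of $\J^*$.
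\end{enumerate}

\begin{proposition}\label{prop:alg}
The algorithm has an accepting run iff some $p$-forest refutes $Q$. Its running time is primitive recursive in $K$, $Q$ and $p$, and it is polynomial in $|\mathcal A|$ when the schema and $p$ are fixed.
\end{proposition}
\begin{proof}
A $p$-forest decomposes into a core and pieces that pass steps 1--3. Conversely, if these steps succeed, take pieces with the guessed profiles and disjoint tree nodes. Their union $\J$ with the core is a $p$-forest. Indeed, a tree node has all its neighbours in its own piece, and the only neighbours ignored in step~3 are tree nodes adjacent to hubs, which are not counted.

It remains to see that $Q$ has a match in $\overline\J$ iff it has one in $\overline{\J^*}$. There is a homomorphism from $\J^*$ to $\overline\J$ that fixes $\Gamma$, so Lemma~\ref{lem:closure} gives the direction from right to left. For the other direction take a match in $\overline\J$. In each piece it uses at most $2n$ tree nodes. Send these to the copy of the corresponding restriction. This preserves the atoms that hold in $\J$. Any other atom is witnessed by a $T$-path in $\J$, with $T$ transitive. Cut this path at its core nodes. Each part is a core edge, or lies in one piece and has its ends in the interface or in the image of the match. Hence its ends are joined by a $T$-edge of $\J^*$, and the atom holds in $\overline{\J^*}$.

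The number and size of the profiles are bounded by a primitive recursive function of the schema and $p$. A piece is a tree of outdegree at most $b$ over a finite alphabet: label each tree node with its type and its edges to the parent and to the hubs. Being a piece with a given profile is expressible in monadic second-order logic, since transitive closure is. By Rabin's theorem~\cite{rabin}, satisfiability of such formulas over these trees is decidable in primitive recursive time. Each test in step~2 involves only the interface, so its cost is bounded independently of $\mathcal A$. The other steps take time $|\J^*|^{O(n)}$ times a polynomial in the input size. \qed
\end{proof}

\section{Answering Conjunctive Queries}\label{sec:answering}

By Lemma~\ref{lem:closure}, a forest that refutes $Q$ yields a countermodel. We now prove a converse, with a value of $p$ that depends only on the schema. Throughout the section we fix a countermodel $\I$.

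\subsection{Witness Systems}

For $x\in\Delta^\I$, collect all elements counted by $x$. Add $m$ witnesses for each axiom $A\subs{\geq}m\,R.B$ with $x\in A^\I$ and $R\notin\TT$. List the collected elements other than $x$, without repetition, as $f_1(x),f_2(x),\dots$ This defines partial functions $f_1,\dots,f_D$. For $X\subseteq\Delta^\I$, let $X^+$ consist of $X$ and all $f_i(x)$ with $x\in X$. Then $|X^+|\leq(D+1)|X|$.

Witnesses for the roles in $\TT$ need more care, because one query atom sees all of them along a path of any length.

\begin{definition}[Witness system]
A \emph{witness system} is a set $V$ of \emph{states} with a surjection $h:V\to\Delta^\I$, partial functions $f_1,\dots,f_D$ on $V$, and transitive relations $\to_T$ for $T\in\TT$. The type of a state $v$ is that of $h(v)$. We require:
\begin{enumerate}[(W1)]
\item $f_i(v)$ is defined iff $f_i(h(v))$ is, and then $h(f_i(v))=f_i(h(v))$;
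\item $v\to_T w$ implies $(h(v),h(w))\in T^\I$;
\item if $h(v)$ has a $T$-successor of some type, then $v\to_T w$ for a state $w$ of that type.
\end{enumerate}
We write $\lk_i(v)$ for the set of roles $R\notin\TT$ with $(h(v),h(f_i(v)))\in R^\I$.
\end{definition}

The model $\I$ is itself a witness system. We shall thin it out with the next lemma. Choosing witnesses that see as little as possible is a known device for transitive relations; compare~\cite{fine,gmprs}.

\begin{lemma}\label{lem:support}
Let $\to$ be a transitive relation on states, and write $v{\uparrow}=\{w\mid v\to w\}$. Call $W\subseteq v{\uparrow}$ a \emph{support} of $v$ if, for every $y\in W\cup\{v\}$, each type occurring in $y{\uparrow}$ occurs in $W\cap y{\uparrow}$. For every colouring $\chi$ of the states with finitely many colours, every state has a support with fewer than $(\theta+1)!$ colours.
\end{lemma}
\begin{proof}
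Let $r$ be the number of types in $v{\uparrow}$. By induction on $r$ we find a support with fewer than $(r+1)!$ colours. For $r=0$ take the empty set.

Let $r>0$. Every $z\in v{\uparrow}\cup\{v\}$ has $z{\uparrow}\subseteq v{\uparrow}$. Call $z$ \emph{full} if $z{\uparrow}$ contains all $r$ types. If $z$ is not full, fix a support $W_z$ of $z$ with fewer than $r!$ colours. Let $\kappa(z)$ record the type of $z$, its colour, whether it is full, and, if it is not, the set $\chi(W_z)$. The map $\kappa$ has finite range.

Choose a full $y$ for which $|\kappa(y{\uparrow})|$ is least. For each of the $r$ types select one value in $\kappa(y{\uparrow})$ with that type. Let $Z$ be the set of states in $y{\uparrow}$ whose value is selected, and let $W$ be the union of $Z$ and the sets $W_z$ for non-full $z\in Z$. If $z\in Z$ is full, then $\kappa(z{\uparrow})=\kappa(y{\uparrow})$ by minimality, so $Z\cap z{\uparrow}$ contains all $r$ types. So does $Z\cap v{\uparrow}=Z$. Every other member of $W$ finds its types in one of the sets $W_z$. Hence $W$ is a support. Each selected value accounts for at most $r!$ colours, and $r\cdot r!<(r+1)!$. \qed
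\end{proof}

Given a finite $M\subseteq\Delta^\I$, let $\Vis_m(v)$ be the set of all $h(w)\in M$ such that $w$ is reachable from $v$ in at most $m$ steps along the $f_i$ and the $\to_T$. From now on let $\ell=4n+1$.

\begin{lemma}\label{lem:sparse}
There is a small $k$ such that, for every finite $M\subseteq\Delta^\I$, some witness system has $|\Vis_\ell(v)|\leq k$ for all states $v$.
\end{lemma}
\begin{proof}
Put $k_0=1$ and $k_{m+1}=1+(D+|\TT|(\theta+1)!)\,k_m$. We construct systems with $|\Vis_m(v)|\leq k_m$, starting with $\I$ for $m=0$, and take $k=k_\ell$.

Given the system for $m$, colour each state $v$ by $\Vis_m(v)\subseteq M$. The new states are the pairs $(v,W)$, where $W=(W_T)_{T\in\TT}$ and $W_T$ is a $\to_T$-support of $v$ with fewer than $(\theta+1)!$ colours. By Lemma~\ref{lem:support} we can fix one such family $W^v$ for every $v$. Define
\begin{gather*}
h(v,W)=h(v),\qquad f_i(v,W)=(f_i(v),W^{f_i(v)}),\\
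(v,W)\to_T(w,W')\quad\text{iff}\quad w\in W_T\text{ and }W'_T\subseteq W_T.
\end{gather*}
Transitivity, (W1) and (W2) are clear. Condition (W3) holds because $W_T$ contains all the required types, and because $W_T\cap w{\uparrow}$ is a support of $w$ whenever $w\in W_T$.

Projection to the first component sends steps to steps, so $\Vis_m(v,W)\subseteq\Vis_m(v)$. The one-step successors of $(v,W)$ project to states of at most $D+|\TT|(\theta+1)!$ colours, and each colour is a set of size at most $k_m$. Hence $|\Vis_{m+1}(v,W)|\leq k_{m+1}$. \qed
\end{proof}

\subsection{Choosing the Hubs}

\begin{definition}[Simulation and substitute]
Fix a witness system and a set $N\subseteq\Delta^\I$. We write $v\preceq_0 w$ if $v$ and $w$ have the same type, and $h(v)\in N$ implies $h(v)=h(w)$. We write $v\preceq_{m+1}w$ if $v\preceq_0w$ and
\begin{itemize}
\item for each $i$, $f_i(v)$ is defined iff $f_i(w)$ is, and in that case $\lk_i(v)=\lk_i(w)$ and $f_i(v)\preceq_m f_i(w)$;
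\item whenever $v\to_T v'$, there is a $w'$ with $w\to_T w'$ and $v'\preceq_m w'$.
\end{itemize}
An \emph{$N$-substitute} of $w$ is a state $v\preceq_\ell w$ with $h(v)\notin N^+$.
\end{definition}

By induction, each $\preceq_m$ is a preorder and contains $\preceq_{m+1}$. We want a set $N$ such that every state outside $N$ has a substitute. Its size will be bounded through a simple case of the known estimates for controlled sequences~\cite{ffss}.

\begin{lemma}\label{lem:length}
Let $x\geq1$, and let $z_x,z_{x+1},\dots,z_y\in\Nat^d$ decrease strictly in the lexicographic order. If the entries of each $z_i$ are at most $2^i$, then $y<F_{2d+2}(x)$.
\end{lemma}
\begin{proof}
For $d=0$ we have $y=x$. Assume the claim for $d$ and put $m=2d+2$. A sequence in $\Nat^{d+1}$ splits into at most $2^x+1$ runs with constant first entry. A run starting at index $i$ ends before $F_m(i)$. Hence
\[
y+1\leq F_m^{2^x+1}(x)\leq F_{m+1}(2^x)\leq F_{m+1}(F_{m+1}(x))\leq F_{m+2}(x),
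\]
which is the claim for $d+1$. \qed
\end{proof}

\begin{proposition}\label{prop:hubs}
There is a small $e$ such that the following holds for $p=\Ack(e)$. There are a witness system and a set $N\subseteq\Delta^\I$ with $|N|\leq p$ such that $o^\I\in N$ for every nominal $\{o\}$, and every state $v$ with $h(v)\notin N$ has an $N$-substitute.
\end{proposition}
\begin{proof}
\emph{Shapes.} Consider any finite $M$ and a system as in Lemma~\ref{lem:sparse}. For a state $v$, list $\Vis_\ell(v)$ without repetition as $a_1(v),\dots,a_k(v)$, padding with blanks, and with $a_1(v)=h(v)$ if $h(v)\in M$. Let $\delta_0^v(w)$ consist of the type of $w$ and the position of $h(w)$ in this list, or $0$ if it is absent. Let $\delta_{m+1}^v(w)$ consist of $\delta_0^v(w)$ and the sets
\[
\{(i,\lk_i(w),\delta^v_m(f_i(w)))\mid f_i(w)\text{ defined}\},\qquad
\{(T,\delta^v_m(w'))\mid w\to_T w'\}.
\]
The \emph{shape} of $v$ is $\delta^v_\ell(v)$. The number $s$ of possible shapes is small. In particular it does not depend on $M$. For $N\subseteq M$ we have:
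\begin{quote}
$(*)$ If $v'$ and $v$ have the same shape, and $a_t(v')=a_t(v)$ for all $t$ with $a_t(v')\in N$, then $v'\preceq_\ell v$.
\end{quote}
To see this, let $w'$ and $w$ be reachable from $v'$ and $v$, respectively, in at most $\ell-m$ steps. Then $\delta_m^{v'}(w')=\delta_m^v(w)$ implies $w'\preceq_m w$, by induction on $m$. The only point to check is the case $h(w')\in N$. There $h(w')=a_t(v')$ for some $t$, and so $h(w)=a_t(v)=h(w')$.

\emph{The selection.} Put $x=s+k+D+\nu+2$ and $L=F_{2k+4}(x)$. Let $N_0$ be the set of elements denoted by nominals. Let $M$ be obtained from $N_0$ by applying $(\cdot)^+$ $L$ times, and fix the witness system for this $M$.

Given $N_i$, suppose that some state $v_i$ with $h(v_i)\notin N_i$ has no $N_i$-substitute. Then put $N_{i+1}=N_i\cup\{h(v_i)\}$. As $v_i$ is not its own substitute, $h(v_i)\in N_i^+$. Thus $N_i\subseteq M$ for $i\leq L$. We show that the process stops at some $i<L$. Then $N=N_i$ has at most $\nu+L$ elements, which is at most $\Ack(e)$ for a small $e$.

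Suppose instead that $v_0,\dots,v_{L-1}$ exist. If $i<j$ and $v_i$, $v_j$ have the same shape, then
\begin{equation}\label{eq:hit}
a_t(v_j)\in N_i^+\quad\text{and}\quad a_t(v_j)\neq a_t(v_i)\qquad\text{for some }t.
\end{equation}
Indeed, if $h(v_j)\in N_i^+$, take $t=1$. Otherwise apply $(*)$, using that $v_j$ is not an $N_i$-substitute of $v_i$.

\emph{Counting.} A \emph{pattern} is a shape together with a partial map from $\{1,\dots,k\}$ to $\Delta^\I$. A state \emph{fits} a pattern if it has that shape and its list extends that map. We construct sets of patterns $P_0,\dots,P_L$ such that every $v_j$ with $j\geq i$ fits a member of $P_i$. The set $P_0$ consists of the $s$ patterns with empty map. To obtain $P_{i+1}$, remove from $P_i$ one pattern that $v_i$ fits, and add all its extensions by one new position with a value in $N_i^+$. If a later $v_j$ fits the removed pattern, then the position $t$ from~\eqref{eq:hit} is outside the domain of that pattern. So $v_j$ fits one of the extensions.

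Associate with $P_i$ the vector in $\Nat^{k+1}$ that counts its patterns with domains of size $0,1,\dots,k$. These vectors decrease strictly in the lexicographic order. Their entries are at most
\[
|P_i|\leq s+i\,k(D+1)(\nu+i)\leq 2^{x+i}.
\]
Lemma~\ref{lem:length} gives $x+L<F_{2k+4}(x)=L$, a contradiction. \qed
\end{proof}

\subsection{Unravelling}

Fix a witness system and a set $N$ of at most $p$ elements that includes those denoted by nominals. Fix also a \emph{replacement} $\rho$, which maps each state $v$ with $h(v)\notin N$ to a state $\rho(v)\preceq_\ell v$. Note that $h(\rho(v))\notin N$. We build an interpretation $\J$ in which each node $u$ has a state $\st(u)$ and the type of that state.

The core is the restriction of $\I$ to $\Gamma=N^+\cup\{a^\I\mid a\in\cn{Ind}\}$, and the hubs are the elements of $N$. For $c\in\Gamma$ choose $\st(c)$ with $h(\st(c))=c$. A node $u$ with $\st(u)=v$ has the following \emph{tasks}.
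\begin{itemize}
\item It has the task $(i,f_i(v))$ whenever $f_i(v)$ is defined, with two exceptions: $u$ is a core node and $h(f_i(v))\in\Gamma$; or $u$ is a tree node and $i$ is its return index, defined below.
\item For each $T\in\TT$ and each type among the $\to_T$-successors of $v$, it has one task $(T,v')$, where $v'$ is such a successor of that type.
\end{itemize}
A task $(\alpha,v')$ of $u$ is carried out as follows. If $h(v')\in N$, draw an \emph{$\alpha$-arc} from $u$ to the hub $h(v')$. Otherwise create a child $u'$ of $u$ with state $\rho(v')$, and draw an $\alpha$-arc from $u$ to $u'$. If in the second case $\alpha$ is a number and $f_j(h(v'))=h(v)$ for some $j$, then $j$ is the \emph{return index} of $u'$.

An $i$-arc from $u$ \emph{carries} the roles in $\lk_i(\st(u))$, and a $T$-arc carries all roles $R$ with $T\subst R$. Each arc contributes to $\J$ an edge for each role it carries. We record three facts.
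\begin{itemize}
\item A tree node has exactly one incoming arc, and no numbered arc leaves a hub. Hence two nodes are joined by at most one numbered arc.
\item Only numbered arcs carry simple roles.
\item A role $T\in\TT$ is carried by $T$-arcs only.
\end{itemize}

\begin{lemma}\label{lem:forest}
If no hub counts a tree node, then $\J$ is a $p$-forest. This is the case if $\rho$ always returns an $N$-substitute.
\end{lemma}
\begin{proof}
Conditions (P1), (P2), the outdegree bound, the A-Box and (N1) are immediate. Tree nodes have the types of elements outside $N$, which gives (N2). Every edge copies an edge of $\I$ between elements of the same types, which gives (N3). The role inclusions hold because the roles carried by an arc are closed under super-roles. For numbered arcs this uses that the roles in $\TT$ have no proper sub-roles. For $R\in\TT$, axioms (N4) hold by (W3).

Now let $u$ be a node and $x=h(\st(u))$. Each defined $f_i(x)$ has a \emph{stand-in} at $u$. It is the end of the $i$-arc from $u$ if there is one. In the two exceptional cases it is $f_i(x)$ itself and the parent of $u$, respectively. The stand-in has the type of $f_i(x)$, and $u$ is joined to it by all roles in $\lk_i(\st(u))$ and by no other simple role. For the parent this follows from $\rho(v')\preceq_1v'$, where $v'$ is the state in the task that created $u$. The stand-ins are distinct from each other and from $u$. As $u$ has the same loops as $x$, this gives the remaining axioms (N4), and also (P4).

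Consider (N5) at a tree node $u$. Apart from $u$ and the stand-ins, the only possible neighbour along a simple role is the parent, when the incoming arc is numbered and $u$ has no return index. In that case $h(v')$ does not count $h(v)$ in $\I$, where $v$ is the state of the parent. So $u$ does not count its parent, and (N5) is inherited from $x$. At a core node that is not a hub, the neighbours along simple roles are its core neighbours in $\I$ and stand-ins for distinct elements outside $\Gamma$. So (N5) is inherited again. At a hub it is inherited if no tree node is counted.

Finally, suppose that a hub $c$ counts a tree node $u$. Then a numbered arc leads from $u$ to $c$, and $c$ counts $h(\st(u))$ in $\I$. Hence $h(\st(u))\in N^+$, and $\st(u)$ is not a substitute. \qed
\end{proof}

\subsection{Mapping Matches Back}

Because of the replacements, $\J$ need not map homomorphically to $\I$. We show that a match of a tame query can still be transferred. A \emph{descent} is either one numbered arc, or a non-empty directed path of $T$-arcs, for a single $T$, whose intermediate nodes are tree nodes. It carries the same roles as each of its arcs. We write $z\trianglelefteq_m w$ if $z$ is a tree node with $\st(z)\preceq_m w$, or $z$ is a hub with $h(w)=z$. Note that $z\trianglelefteq_m w$ and $w\preceq_m w'$ imply $z\trianglelefteq_m w'$.

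\begin{lemma}\label{lem:descent}
Let a descent lead from $u$ to $z$, and let $\st(u)\preceq_{m+1}w$ with $m<\ell$. Then there is a state $w'$ such that $z\trianglelefteq_m w'$, and $(h(w),h(w'))\in R^\I$ for every role $R$ carried by the descent.
\end{lemma}
\begin{proof}
The end $z'$ of the arc drawn for a task $(\alpha,v')$ satisfies $z'\trianglelefteq_\ell v'$. So for an $i$-arc we can take $w'=f_i(w)$.

For a path of $T$-arcs we show, by induction on its length, that $\st(u)\to_T v''$ for some $v''$ with $z\trianglelefteq_{\ell-1}v''$. Let the first arc be drawn for the task $(T,v')$. If it is the only arc, take $v''=v'$. Otherwise it ends in a tree node with state $\rho(v')$. By induction, $\rho(v')\to_T v_1$ for some $v_1$ with $z\trianglelefteq_{\ell-1}v_1$. Since $\rho(v')\preceq_\ell v'$, there is a $v''$ with $v'\to_T v''$ and $v_1\preceq_{\ell-1}v''$. Transitivity gives $\st(u)\to_T v''$, which completes the induction.

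Now $\st(u)\preceq_{m+1}w$ yields a $w'$ with $w\to_T w'$ and $v''\preceq_m w'$. By (W2) this $w'$ is as required. \qed
\end{proof}

\begin{lemma}\label{lem:map}
For every set $X$ of at most $4n$ tree nodes there is a type-preserving map $g:\Gamma\cup X\to\Delta^\I$ that fixes $\Gamma$ and has the following property. If $u,z\in\Gamma\cup X$ and a descent from $u$ to $z$ carries $R$, then $(g(u),g(z))\in R^\I$.
\end{lemma}
\begin{proof}
Let $r(u)$ be the number of members of $X$ on the branch from the root to $u$, including $u$. Working downwards, we choose for $u\in\Gamma\cup X$ a state $\gamma(u)$ with $\st(u)\preceq_{\ell-r(u)}\gamma(u)$. On $\Gamma$ let $\gamma=\st$. For $z\in X$, let $u$ be its nearest proper ancestor in $\Gamma\cup X$. If the tree path from $u$ to $z$ is a descent, obtain $\gamma(z)$ from $\gamma(u)$ by Lemma~\ref{lem:descent}. Otherwise let $\gamma(z)=\st(z)$. Put $g=h\circ\gamma$.

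Consider a descent from $u$ to $z$ with no intermediate node in $X$. If $z\in X$, the property holds by construction. If $z$ is a hub, it holds by Lemma~\ref{lem:descent}, since $\ell-r(u)\geq1$. Any other descent is a concatenation of such descents for one $T\in\TT$, and $T^\I$ is transitive. \qed
\end{proof}

\begin{proposition}\label{prop:nomatch}
If $Q$ is tame, then $Q$ has no match in $\overline\J$.
\end{proposition}
\begin{proof}
Let $T\in\TT$, and consider a $T$-path in $\J$ that uses no loops. Cut it at its core nodes. Each part is a core edge or a \emph{segment}, that is, a path that contains a tree node and has no intermediate core node. Each step of a segment follows a $T$-arc forwards or a $T^-$-arc backwards. A forward step is never followed by a backward step, as the tree node between them would have two incoming arcs. So the segment has an \emph{apex}, from which a descent of $T^-$-arcs leads to its first node $u$ and a descent of $T$-arcs leads to its last node $z$. One of the two descents may be absent. If a map $g$ from Lemma~\ref{lem:map} is defined on $u$, $z$ and the apex, then $(g(u),g(z))\in T^\I$. In particular, every segment with both ends in $\Gamma$ has $(u,z)\in T^\I$.

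Suppose that $\mu$ is a match in $\overline\J$. For each role atom $R(x,y)$ that does not already hold in $\J$, fix a path as above from $\mu(x)$ to $\mu(y)$, for a transitive $T\subst R$. Tameness ensures that $T\in\TT$. Only the first and the last part of this path can have an end outside $\Gamma$. Let $X$ consist of the tree nodes among the values of $\mu$ and the apexes of these first and last parts. Then $|X|\leq4n$. Let $g$ be given by Lemma~\ref{lem:map}.

By the first paragraph and the transitivity of $T^\I$, the assignment $g\circ\mu$ satisfies the atoms for which a path was fixed. Every other atom holds in $\J$ through a type, a core edge or a single arc, and is preserved as well. So $g\circ\mu$ is a match in $\I$, a contradiction. \qed
\end{proof}

\begin{theorem}\label{thm:forest}
Suppose that $Q$ is tame for $K$, or that $K$ lacks one of the five features. Let $p$ be as in Proposition~\ref{prop:hubs}. Then $K\not\models Q$ iff some $p$-forest refutes $Q$.
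\end{theorem}
\begin{proof}
The direction from right to left is Lemma~\ref{lem:closure}. For the converse, let $\I$ be a countermodel. If $Q$ is tame, take the system and the set $N$ of Proposition~\ref{prop:hubs}, and let $\rho$ choose substitutes. Then apply Lemma~\ref{lem:forest} and Proposition~\ref{prop:nomatch}. If $K$ has no transitive roles or no role inclusions, every query is tame.

In the three remaining cases, use $\I$ as the witness system, let $N$ be the set of elements denoted by nominals, and let $\rho$ be the identity. Then $h\circ\st$ is a homomorphism from $\J$ to $\I$. By Lemma~\ref{lem:closure}, $Q$ has no match in $\overline\J$. It remains to ensure (P3). Without nominals there are no hubs, and without number restrictions nothing is counted.

Without inverses, let the numbered arcs that end in hubs carry only the role names in $\lk_i$, and not the inverse roles. This deletes only edges $r(c,u)$ from a hub $c$ to a tree node $u$, with $r$ a role name. As the axioms mention only role names, the role inclusions still hold, and so do all the witnesses for (N4) found in Lemma~\ref{lem:forest}. Deleting these edges violates no other axiom. No simple role name now leads from a hub to a tree node, so (P3) holds. \qed
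\end{proof}

\section{Complexity}

The upper bounds will follow from Theorem~\ref{thm:forest}. The lower bounds are easier to state with UCQs, so we first remove the disjunction. We use a variant of the folklore device of an element in which every CQ matches.

\begin{lemma}\label{lem:cq}
Let $K$ be an \dl{ALCOIF} or \dl{SHOIF} knowledge base with a nominal $\{o\}$. Let $Q=q_1\vee\dots\vee q_m$, where each $q_i$ is connected and has no individuals. One can compute in polynomial time a knowledge base $K'$ in the same logic and a CQ $q$ such that $K\models Q$ iff $K'\models q$. The new schema depends only on the old one, and has the same R-Box, nominals and functionality axioms.
\end{lemma}
\begin{proof}
Take a fresh concept name $U$, fresh role names $g,g_1,\dots,g_m$ and a fresh individual $a_*$. Replace each concept inclusion $C\subs C'$, except the functionality axioms, by $U\sqcap C\subs C'$. Add $U\subs\forall R.U$ for all old roles and their inverses, and $U(a)$ for all old individuals. Add $g(o,a_*)$, and add $A(a_*)$ and $r(a_*,a_*)$ for all old concept and role names. Finally add, for each $i$,
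\[
U\subs\exists g^-.\exists g_i^-.C_i,\qquad\text{where $C_i$ is the conjunction of $\exists g_j.\{o\}$ over $j\neq i$.}
\]
Rename the $q_i$ apart and pick a variable $x_i$ of $q_i$. Let $q$ be the existential closure of $\bigwedge_i\big(g_i(z,y_i)\wedge g(y_i,x_i)\wedge q_i\big)$, where the quantifiers of the $q_i$ have been dropped.

The restriction of a model of $K'$ to $U$ is a model of $K$. If $K\models Q$, some $q_i$ matches there. The last axiom provides values for $y_i$ and $z$. For $j\neq i$, send $y_j$ to $o$ and all variables of $q_j$ to $a_*$. This is a match of $q$.

Conversely, let $\I$ be a countermodel for $K$ and $Q$. Interpret $U$ as $\Delta^\I$, and add a new element $a_*$ with just its asserted facts. For each $x\in\Delta^\I$ and each $i$, add new elements $y_{x,i}$ and $z_{x,i}$ with the edges $g(y_{x,i},x)$, $g_i(z_{x,i},y_{x,i})$ and $g_j(z_{x,i},o)$ for $j\neq i$. The result is a model of $K'$. A match of $q$ would send $z$ to some $z_{x,i}$, hence $x_i$ to $x$, and hence the connected query $q_i$ into $\I$. \qed
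\end{proof}

A \emph{domino system} is a finite set of tiles with binary relations $H_1$ and $H_2$. In a \emph{tiling} of a subset of $\Nat^2$, the tiles at positions that are consecutive in coordinate $i$ must be related by $H_i$. A \emph{framed} system also specifies the tiles allowed along each of the four sides of a square. We use two consequences of the standard encoding of Turing machine configurations as rows of tiles~\cite{veb}.
\begin{enumerate}[(D1)]
\item From a deterministic machine and a word $w$ one can compute in polynomial time a framed system with the following properties. If some square $[0,m]^2$ can be tiled, then $w$ is accepted. If $w$ is accepted within $\tau$ steps, then every square with $m\geq\tau+|w|+2$ can be tiled.
\item There is a fixed domino system for which it is undecidable whether a given finite sequence of tiles begins the bottom row of a tiling of $\Nat^2$.
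\end{enumerate}
In both reductions each tile $\sigma$ has a concept name $A_\sigma$.

\subsection{Combined Complexity}

For $k\geq1$ we construct an \dl{ALCOIF} knowledge base $K_k$ and a UCQ $Q_k$, both of size polynomial in $k$. Every countermodel will contain a finite square grid, and its side can be as long as $F_k(1)$.

\emph{Numbers} are linked by a successor role $s$. All but the first two have $k$ digits, which are again numbers and are given by roles $d_1,\dots,d_k$. We write $d_{k+1}$ for $s^-$. The T-Box says that $\cn{Zero}$, $\cn{One}$ and $\cn{Big}$ are pairwise disjoint, and that
\[
\begin{array}{l@{\qquad}l}
\top\subs{\leq}1\,s.\top & \cn{Num}\equiv\cn{Zero}\sqcup\cn{One}\sqcup\cn{Big}\\
\cn{Zero}\equiv\{o\},\quad \cn{Zero}\subs\exists s.\top & \cn{One}\equiv\exists s^-.\cn{Zero}\\
\cn{One}\sqcup\cn{Big}\subs\forall s.\cn{Big} & \cn{Big}\subs\exists d_j.\cn{Num}\quad(1\leq j\leq k+1).
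\end{array}
\]
\emph{Points} have coordinates given by roles $p_1,p_2$, and neighbours given by roles $e_1,e_2$. For $i=1,2$ we add
\[
\begin{array}{l@{\qquad}l}
\cn{Pt}\subs\exists p_i.\cn{Num} & \cn{Pt}\sqcap\exists p_i.\exists s.\top\subs\exists e_i.\cn{Pt}\\
\cn{Eq}\subs\forall e_1.\forall e_2.\cn{Eq} & \cn{Eq}\sqcup\cn{Gt}\subs\forall e_1.\cn{Gt}.
\end{array}
\]
The A-Box is $\{\cn{Pt}(a_0),\cn{Eq}(a_0),p_1(a_0,o),p_2(a_0,o)\}$. The points serve as a table in which the query can look up the order of two numbers. Define
\begin{align*}
\mathit{gt}(w,w')&:=\exists u\,\big(\cn{Gt}(u)\wedge p_1(u,w)\wedge p_2(u,w')\big),\\
\mathit{same}_j(y,z)&:=\cn{Big}(y)\wedge\cn{Big}(z)\wedge\textstyle\bigwedge_{1\leq i\leq j}\exists w\,\big(d_i(y,w)\wedge d_i(z,w)\big),\\
\mathit{above}_j(y,z)&:=\mathit{same}_{j-1}(y,z)\wedge\exists w,w'\big(d_j(y,w)\wedge d_j(z,w')\wedge\mathit{gt}(w,w')\big),\\
\mathit{geq}_j(y,z)&:=\mathit{same}_j(y,z)\vee\textstyle\bigvee_{1\leq i\leq j}\mathit{above}_i(y,z).
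\end{align*}
Let $\mathit{diff}(y,z)$ be the disjunction of all $\mathit{above}_j(y,z)$ and $\mathit{above}_j(z,y)$ with $1\leq j\leq k$, and of all $A(y)\wedge B(z)$ with distinct $A,B\in\{\cn{Zero},\cn{One},\cn{Big}\}$. The query $Q_k$ is the disjunction of the existential closures of
\begin{align}
&d_j(y,z)\wedge\mathit{geq}_{j-1}(y,z)&&(1\leq j\leq k+1),\label{q:digit}\\
&e_i(u,u')\wedge p_i(u,x)\wedge s(x,y)\wedge p_i(u',z)\wedge\mathit{diff}(y,z)&&(i=1,2),\label{q:inc}\\
&e_i(u,u')\wedge p_{3-i}(u,y)\wedge p_{3-i}(u',z)\wedge\mathit{diff}(y,z)&&(i=1,2).\label{q:keep}
\end{align}
Multiplying out gives polynomially many connected CQs.

\begin{lemma}\label{lem:rigid}
Every countermodel for $K_k$ and $Q_k$ contains an $s$-path $c_0,\dots,c_m$ from $o$ to an element without $s$-successors such that, for all $a,a'\leq m$, some point $u$ satisfies $p_1(u,c_a)$ and $p_2(u,c_{a'})$.
\end{lemma}
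\begin{proof}
Call a number $y$ \emph{recognisable} if $\mathit{diff}(y,z)$ holds for every number $z\neq y$. The concepts $\cn{Zero}$ and $\cn{One}$ are singletons $\{c_0\}$ and $\{c_1\}$, so $c_0$ and $c_1$ are recognisable. Suppose that $c_0,\dots,c_m$, with $m\geq1$, is an $s$-path of distinct recognisable numbers.

Let $u$ be a point with coordinates $(c_a,c_{a'})$, where $a<m$ and $a'\leq m$. It has an $e_1$-successor in $\cn{Pt}$. As \eqref{q:inc} and \eqref{q:keep} have no match, that successor has the coordinates $(c_{a+1},c_{a'})$. The symmetric statement holds for $e_2$. Starting from $a_0$ we therefore reach points for all $a,a'\leq m$. If $a>a'$, the point reached along $(e_1e_2)^{a'}e_1^{a-a'}$ is in $\cn{Gt}$. So $\mathit{gt}(c_a,c_{a'})$ holds for $m\geq a>a'$.

Let $Y$ be the set of numbers outside $\{c_0,\dots,c_m\}$, and suppose that $Y\neq\emptyset$. All its members are in $\cn{Big}$. Fix, once for the whole proof, a $d_j$-successor $y[j]\in\cn{Num}$ for every $y\in\cn{Big}$ and every $j\leq k+1$. We define non-empty sets $Y=Y_0\supseteq\dots\supseteq Y_k$ with the following invariant. The members $y$ of $Y_j$ agree on $y[1],\dots,y[j]$, and for $y\in Y_j$ and $z\in Y\setminus Y_j$ some $\mathit{above}_i(y,z)$ with $i\leq j$ holds.

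The invariant gives $\mathit{geq}_j(y,z)$ for all $y\in Y_j$ and $z\in Y$. Since \eqref{q:digit} has no match, $y[j+1]\in\{c_0,\dots,c_m\}$ for all $y\in Y_j$. For $j<k$, let $Y_{j+1}$ consist of those $y\in Y_j$ for which the index of $y[j+1]$ is largest. By what we proved about $\mathit{gt}$, the invariant is maintained. For $j=k$ we learn that each $y\in Y_k$ has an $s$-predecessor among $c_0,\dots,c_m$. As $s$ is functional and $y\in Y$, that predecessor is $c_m$. So $Y_k$ has a single element $c_{m+1}$. It is recognisable: $\mathit{diff}(c_{m+1},z)$ holds for the other $z\in Y$ by the invariant, and for $z\in\{c_0,\dots,c_m\}$ because $\mathit{diff}$ is symmetric.

Thus the path can be extended as long as $Y\neq\emptyset$. The indices of the digits $c_{m+1}[1],\dots,c_{m+1}[k]$ form a vector in $\Nat^k$. A number found later lies in some $Y_j\setminus Y_{j+1}$, so its vector is lexicographically smaller. Hence the process stops, with $\cn{Num}=\{c_0,\dots,c_m\}$.

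An $s$-successor of $c_m$ would be in $\cn{Big}$, so it would be some $c_a$ with $2\leq a\leq m$. When $c_a$ was found, $c_m$ was in $Y$, so $\mathit{geq}_k(c_a,c_m)$ holds. This would give a match of \eqref{q:digit} with $j=k+1$. \qed
\end{proof}

\begin{lemma}\label{lem:long}
Let $m=F_k(1)$. There is a countermodel for $K_k$ and $Q_k$ whose numbers are $0,\dots,m$, with $s$ the successor relation, and whose points are the pairs in $[0,m]^2$, with $p_1,p_2$ the projections.
\end{lemma}
\begin{proof}
Let $o=0$, $a_0=(0,0)$ and $\cn{Big}=[2,m]$. Let $e_i$ increment coordinate $i$, and let $\cn{Eq}$ and $\cn{Gt}$ be the relations $=$ and $>$.

To define the digits we divide $\cn{Big}$ into nested \emph{blocks}. A block of level $j$ has the form $(x,F_{k-j}(x)]$. The only block of level $0$ is $(1,m]$. By the recursion for $F$, a block $(x,F_{k-j+1}(x)]$ of level $j-1$ splits into $x+1$ consecutive blocks of level $j$. Give their members the $j$th digits $x,x-1,\dots,0$, in this order. The blocks of level $k$ are singletons.

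Let $1\leq j\leq k+1$, let $y$ lie in the block $(x,F_{k-j+1}(x)]$ of level $j-1$, and suppose $d_j(y,z)$. Then $z\leq x$. So either $z\notin\cn{Big}$, or $z$ lies in an earlier block of level $j-1$. In the second case the first $j-1$ digits of $z$ are lexicographically larger than those of $y$. Hence \eqref{q:digit} has no match. Neither have \eqref{q:inc} and \eqref{q:keep}, because $\mathit{diff}(y,y)$ never holds. The axioms are clearly satisfied. \qed
\end{proof}

\begin{theorem}\label{thm:ack}
Entailment of CQs and of UCQs is \ack-complete in combined complexity for \dl{ALCOIF}, \dl{ALCHOIQ} and \dl{SOIQ}, and for \dl{SHOIQ} with tame queries.
\end{theorem}
\begin{proof}
In all these cases the query is tame. By Theorem~\ref{thm:forest} and Proposition~\ref{prop:alg}, trying all runs of the algorithm decides entailment in time primitive recursive in the input and $p=\Ack(e)$. This proves membership.

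For hardness, let a deterministic machine decide a language in time $\Ack(\pi(|w|))$, with $\pi$ primitive recursive. Given $w$, put $k=\pi(|w|)+|w|+3$. Since $F_j(1)\geq j$ for all $j$,
\[
F_k(1)=F_{k-1}(F_{k-1}(1))\geq\Ack(k-1)\geq\Ack(\pi(|w|))+|w|+2.
\]
Take the framed system of (D1), and add $\cn{Pt}\subs\bigsqcup_\sigma A_\sigma$ to $K_k$. Add $A_\sigma\sqcap\exists p_i.\cn{Zero}\subs\bot$ if $\sigma$ is not allowed on the side where coordinate $i$ is $0$. Add $A_\sigma\sqcap\exists p_i.\forall s.\bot\subs\bot$ if $\sigma$ is not allowed on the opposite side. For $(\sigma,\sigma')\notin H_i$, add to $Q_k$ the CQ
\[
p_i(u,x)\wedge s(x,y)\wedge p_i(u',y)\wedge p_{3-i}(u,z)\wedge p_{3-i}(u',z)\wedge A_\sigma(u)\wedge A_{\sigma'}(u').
\]
Given a countermodel, use Lemma~\ref{lem:rigid} to choose a point for each pair of coordinates, and choose a tile of that point. This tiles a square, so $w$ is accepted. Conversely, if $w$ is accepted, then $[0,F_k(1)]^2$ has a tiling, and Lemma~\ref{lem:long} turns it into a countermodel. The reduction is primitive recursive and \ack{} is closed under complement. With Lemma~\ref{lem:cq} we obtain hardness for CQs in \dl{ALCOIF}. \qed
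\end{proof}

\subsection{Data Complexity}

\begin{theorem}\label{thm:conp}
UCQ entailment over \dl{SHOIQ} knowledge bases is in \conp{} in data complexity if the query is tame or one of the five features is absent.
\end{theorem}
\begin{proof}
The number $p$ in Theorem~\ref{thm:forest} depends only on the schema. By Proposition~\ref{prop:alg}, non-entailment is in \textsc{NP}. \qed
\end{proof}

The hypothesis cannot be removed. In $K_k$ an address has a bounded number of digits. A transitive role with a sub-role lets the query compare addresses of unbounded length, and then the induction that makes numbers unique never stops.

\begin{theorem}\label{thm:undec}
There are a fixed \dl{SHOIF} T-Box $\mathcal T$, a fixed R-Box $\mathcal R$ and a fixed CQ $q$ such that it is undecidable, given $\mathcal A$, whether $\langle\mathcal A,\mathcal R,\mathcal T\rangle\models q$. One nominal, one functional role, one transitive role and one role inclusion suffice.
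\end{theorem}
\begin{proof}
By Lemma~\ref{lem:cq} it is enough to give a UCQ with connected disjuncts and no individuals. We use the domino system of (D2). The R-Box declares $t$ transitive and contains $\nx\subs t$. Each number will own a row of cells, each cell names its column by pointing to a number, and the $j$th number marks its $j$th cell as diagonal. The T-Box consists of $\top\subs{\leq}1\,s.\top$, $\cn{Off}\equiv\neg\cn{Diag}$ and
\begin{align*}
\cn{Num}&\subs\exists s.\cn{Num}\sqcap\exists\nx.(\cn{Cell}\sqcap\exists\col.\{o\}),\\
\cn{Cell}&\subs\exists\nx.\cn{Cell}\sqcap\exists\col.\cn{Num}\sqcap\textstyle\bigsqcup_\sigma A_\sigma,\\
\{o\}&\subs\cn{Num}\sqcap\forall\nx.(\cn{Diag}\sqcap\forall t.\cn{Off}),\\
\cn{Num}\sqcap\neg\{o\}&\subs\exists s^-.\cn{Num}\sqcap\forall\nx.\cn{Off},\\
A_\sigma&\subs\forall\nx.\neg A_{\sigma'}\qquad\text{for }(\sigma,\sigma')\notin H_1.
\end{align*}
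Write $\varphi$ for $t(x,u)\wedge t(y,v)\wedge\col(u,z)\wedge\col(v,z)$. The disjuncts of the query are the existential closures of
\begin{align}
&s(x,y)\wedge\varphi\wedge\nx(v,v')\wedge\cn{Diag}(u)\wedge\cn{Off}(v'),\label{u:fwd}\\
&s(x,y)\wedge\varphi\wedge\nx(v,v')\wedge\cn{Off}(u)\wedge\cn{Diag}(v'),\label{u:bwd}\\
&\col(w,x)\wedge\nx(w,w')\wedge\col(w',y)\wedge\varphi\wedge\nx(v,v')\wedge\cn{Diag}(u)\wedge\cn{Off}(v'),\label{u:col}\\
&s(x,y)\wedge\varphi\wedge A_\sigma(u)\wedge A_{\sigma'}(v)\qquad\text{for }(\sigma,\sigma')\notin H_2.\label{u:tile}
\end{align}
For a sequence of tiles $\sigma_0,\dots,\sigma_m$, the A-Box contains $\nx(o,a_0)$ and $\col(a_0,o)$, the assertions $\nx(a_j,a_{j+1})$ for $j<m$, and $\cn{Cell}(a_j)$ and $A_{\sigma_j}(a_j)$ for $j\leq m$. We show that a countermodel exists iff the sequence begins the bottom row of a tiling of $\Nat^2$.

\emph{From a tiling to a countermodel.} Take numbers $c_0=o,c_1,\dots$ and cells $(j,i)\in\Nat^2$, with $a_j=(j,0)$. The edges are
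\[
s(c_i,c_{i+1}),\quad\nx(c_i,(0,i)),\quad\nx((j,i),(j+1,i)),\quad\col((j,i),c_j),
\]
and $t$ is the transitive closure of $\nx$. Let $\cn{Diag}$ consist of the cells $(i,i)$, and interpret the $A_\sigma$ by the tiling. This is a model. In each of \eqref{u:fwd}--\eqref{u:tile} the role atoms force $x=c_i$, $y=c_{i+1}$, $u=(j,i)$ and $v=(j,i+1)$ for some $i,j$. In the first three they also force $v'=(j+1,i+1)$. So the concept atoms cannot hold, and there is no match.

\emph{From a countermodel to a tiling.} Let $c_0=o$, and let $c_{i+1}$ be the unique $s$-successor of $c_i$. All the $c_i$ are numbers. For every number $x$, whether or not it is one of the $c_i$, choose a $\nx$-path $x,x[0],x[1],\dots$ such that the $x[j]$ are cells and $\col(x[0],o)$ holds. For $x=o$, choose it with $o[j]=a_j$ for $j\leq m$. Note that $t(x,x[j])$ holds for all $j$. We prove by induction on $j$ that, for every number $x$,
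\[
\text{(A$_j$)}\quad x[j]\in\cn{Diag}\ \text{ iff }\ x=c_j,\qquad\qquad\text{(B$_j$)}\quad\col(x[j],c_j).
\]
For $j=0$ this follows from the axioms and the choice of $x[0]$. Assume (A$_j$) and (B$_j$). By (B$_j$), any two numbers $x,y$ satisfy $\varphi$ with $u=x[j]$, $v=y[j]$ and $z=c_j$.

We first prove (A$_{j+1}$). Since $c_j[j]\in\cn{Diag}$ and \eqref{u:fwd} has no match, $c_{j+1}[j+1]\in\cn{Diag}$. Conversely, let $y$ be a number with $y[j+1]\in\cn{Diag}$. Then $y\neq o$, because all $t$-successors of $o[0]$ are in $\cn{Off}$. So $s(x,y)$ holds for some number $x$. As \eqref{u:bwd} has no match, $x[j]\in\cn{Diag}$. Hence $x=c_j$, and $y=c_{j+1}$ by functionality.

For (B$_{j+1}$), let $w$ and $w'$ be the cells with indices $j$ and $j+1$ in the row of some number. Then $\col(w,c_j)$ holds, and $\col(w',y)$ holds for some number $y$. Consider \eqref{u:col} with $x=c_j$, $u=c_j[j]$, $v=y[j]$ and $v'=y[j+1]$. All atoms other than $\cn{Off}(v')$ hold, so $y[j+1]\in\cn{Diag}$. By (A$_{j+1}$), $y=c_{j+1}$. This completes the induction.

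Now place at $(j,i)$ a tile $\sigma$ with $c_i[j]\in A_\sigma$, taking $\sigma_j$ when $i=0$ and $j\leq m$. The last axiom ensures $H_1$. By (B$_j$) and because \eqref{u:tile} has no match, $H_2$ holds as well. \qed
\end{proof}

\begin{corollary}
CQ entailment is undecidable in \dl{SHOIN}, \dl{SHOIQ} and \dl{SROIQ}, and hence in OWL~DL and OWL~2~DL.
\end{corollary}

\begin{theorem}\label{thm:main}
Let $\mathcal L$ extend \dl{ALC} by any subset of the five features of \dl{SHOIQ}.
\begin{enumerate}
\item If at least one feature is missing, then entailment of CQs and of UCQs in $\mathcal L$ is \conp-complete in data complexity.
\item If $\mathcal L$ is \dl{SHOIQ}, then entailment is \conp-complete in data complexity for tame queries, and it is undecidable for some fixed schema with a single CQ.
\end{enumerate}
\end{theorem}
\begin{proof}
Membership is Theorem~\ref{thm:conp}, and undecidability is Theorem~\ref{thm:undec}. Hardness is well known already for \dl{ALC}~\cite{schaerf}. For instance, take the axioms $\top\subs A_1\sqcup A_2\sqcup A_3$ and $A_i\sqcap\exists r.A_i\subs B$ for $i=1,2,3$. A graph, written as an A-Box over $r$, entails $\exists x\,B(x)$ iff it is not 3-colourable. \qed
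\end{proof}

\begin{thebibliography}{99}

\bibitem{bed} B.~Bednarczyk. Data complexity in expressive description logics with path expressions. In \emph{Proc.\ IJCAI}, 2024. arXiv:2406.07095.

\bibitem{ceo} D.~Calvanese, T.~Eiter, and M.~Ortiz. Regular path queries in expressive description logics with nominals. In \emph{Proc.\ IJCAI}, 2009.

\bibitem{ffss} D.~Figueira, S.~Figueira, S.~Schmitz, and Ph.~Schnoebelen. Ackermannian and primitive-recursive bounds with Dickson's Lemma. In \emph{Proc.\ LICS}, 2011.

\bibitem{fine} K.~Fine. Logics containing K4. Part II. \emph{J.\ Symbolic Logic}, 50(3), 1985.

\bibitem{ghls} B.~Glimm, I.~Horrocks, C.~Lutz, and U.~Sattler. Conjunctive query answering for the description logic \dl{SHIQ}. \emph{J.\ Artificial Intelligence Research}, 31, 2008.

\bibitem{gkl} B.~Glimm, Y.~Kazakov, and C.~Lutz. Status \dl{QIO}: An update. In \emph{Proc.\ Description Logics Workshop}, 2011.

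\bibitem{gmprs} T.~Gogacz, F.~Murlak, M.~Przyby{\l}ko, A.~Rogova, and M.~Skrzypczak. Partially finite model reasoning in description logics. arXiv:2604.25549, 2026.

\bibitem{oce08} M.~Ortiz, D.~Calvanese, and T.~Eiter. Data complexity of query answering in expressive description logics via tableaux. \emph{J.\ Automated Reasoning}, 41(1), 2008.

\bibitem{ocef} M.~M.~Ortiz de la Fuente, D.~Calvanese, T.~Eiter, and E.~Franconi. Data complexity of answering conjunctive queries over \dl{SHIQ} knowledge bases. arXiv:cs/0507059, 2005.

\bibitem{ph} I.~Pratt-Hartmann. Data-complexity of the two-variable fragment with counting quantifiers. \emph{Information and Computation}, 207(8), 2009.

\bibitem{rabin} M.~O.~Rabin. Decidability of second-order theories and automata on infinite trees. \emph{Trans.\ Amer.\ Math.\ Soc.}, 141, 1969.

\bibitem{rud} S.~Rudolph. Undecidability results for database-inspired reasoning problems in very expressive description logics. In \emph{Proc.\ KR}, 2016.

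\bibitem{rg} S.~Rudolph and B.~Glimm. Nominals, inverses, counting, and conjunctive queries or: Why infinity is your friend! \emph{J.\ Artificial Intelligence Research}, 39, 2010.

\bibitem{schaerf} A.~Schaerf. On the complexity of the instance checking problem in concept languages with existential quantification. \emph{J.\ Intelligent Information Systems}, 2(3), 1993.

\bibitem{schmitz} S.~Schmitz. Complexity hierarchies beyond Elementary. \emph{ACM Trans.\ Computation Theory}, 8(1), 2016.

\bibitem{veb} P.~van Emde Boas. The convenience of tilings. In \emph{Complexity, Logic, and Recursion Theory}. Marcel Dekker, 1997.

\end{thebibliography}

\end{document}
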